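\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb, mathpazo}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Rl{{\mathbb{R}}}
\def\Cx{{\mathbb{C}}}
\def\T{{\mathbb{T}}}
\def\cS{{\mathcal{S}}}
\def\cM{{\mathcal{M}}}
\def\cA{{\mathcal{A}}}
\def\cD{{\mathcal{D}}}
\def\cE{{\mathcal{E}}}
\def\cP{{\mathcal{P}}}
\def\cH{{\mathcal{H}}}
\def\Det{{\mathrm{Det}\,}}
\def\sgn{{\mathrm{sgn}\,}}
\def\Re{{\mathrm{Re}\,}}
\def\Im{{\mathrm{Im}\,}}
\def\const{{\mathrm{const}\,}}

\begin{document}

\title{Exact~$\cS^p$ norms of triangular truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A question going back to Gohberg and Krein asks whether the best
  constant in Matsaev's theorem on Volterra operators equals the
  $L^p$ norm of the classical Hilbert transform.  We show that it does
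  for every $1<p<\infty$.  We also show that triangular truncation has
  norm $1/\sin(\pi/p)$ on the Schatten class~$\cS^p$.  The same bounds
  hold in every finite subdiagonal algebra.  The central observation
  is that Koplienko's spectral shift functions for the rotated real
  parts of a triangular operator are the projections of a single
  non-negative function on the plane.
\end{abstract}

\maketitle

Matsaev~\cite{Ma} proved that if the imaginary part of a Volterra
(that is, compact and quasinilpotent) operator belongs to~$\cS^p$,
$1<p<\infty$, then so does its real part.  The problem of finding the
best constant in this theorem goes back to Gohberg and
Krein~\cite[Chapter~III]{GK}.  They showed that it is at least
$$ h_p := \max\Bigl\{\tan\frac{\pi}{2p},\ \cot\frac{\pi}{2p}\Bigr\}, $$
with equality when $p$ or its conjugate is a power of~$2$.  The
companion problem is to compute the norms on $\cS^p(\ell^2)$ of the
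triangular truncation $\cP$ and of the matrix Hilbert transform~$\cH$,
$$ \cP (x_{jk}) = (1_{j\le k}\, x_{jk}), \qquad
   \cH (x_{jk}) = (-i\,\sgn(k-j)\, x_{jk}). $$
We settle both problems.

\begin{theorem}\label{Schatten}
  Let $1<p<\infty$.
  \begin{enumerate}
  \item If $V$ is a Volterra operator and $\Im V\in\cS^p$, then
    $\|\Re V\|_p\le h_p\|\Im V\|_p$.  The constant $h_p$ is the best
    possible.
  \item $\|\cP\|_{\cS^p\to\cS^p}=1/\sin(\pi/p)$ and
    $\|\cH\|_{\cS^p\to\cS^p}=h_p$.
  \end{enumerate}
\end{theorem}

These are the constants of the scalar theory on $L^p(\T)$, where the
lower bounds are due to Gohberg and Krupnik (see~\cite{GKr, HV}) and
the upper bounds to Pichorides~\cite{Pi} and Cole (conjugation) and to
Hollenbeck and Verbitsky~\cite{HV} (Riesz projection).  For~$\cS^p$,
the only earlier exact values known to us concern powers of~$2$ and
their conjugates; see~\cite{GK} and the work of Neuwirth and
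Ricard~\cite{NR}.  Triangular matrices and $H^\infty(\T)$ are both
subdiagonal algebras in the sense of Arveson~\cite{Ar}.  In that
setting $\cP$ and $\cH$ were shown to be bounded by
Randrianantoanina~\cite{Ra} and by Marsalli and West~\cite{MW}.  We
deduce Theorem~\ref{Schatten} from the sharp form of their result,
which is Theorem~\ref{Main} below.

\begin{theorem*}
  For every finite subdiagonal algebra and every $1<p<\infty$, the
  Riesz projection has norm at most $1/\sin(\pi/p)$ on $L^p$, and the
  Hilbert transform has norm at most~$h_p$.
\end{theorem*}

Our argument has a parallel in work of Potapov and Sukochev~\cite{PS}.
They proved that $\|H+V\|_p^p$ is as smooth as its commutative analog
by treating it as a trace and handling its Taylor remainder with the
theory of spectral shift functions~\cite{Ko, PSS}.  We use the second
order remainder, for all the operators $\Re(e^{-i\theta}Z)$ at once,
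and we exploit its sign instead of its size.  The corresponding
spectral shift functions come from one non-negative function
on~$\Cx$ (Theorem~\ref{Planar}).  This makes the subharmonic functions
of Pichorides, Ess\'en~\cite{Es} and Verbitsky~\cite{Ve} available for
operators.  On the way we obtain a short proof, valid for any finite
trace, of Hein\"avaara's theorem~\cite{He} that real planes in $\cS^p$,
$p>1$, embed isometrically into~$L^p$.

In the last section we compute, as an application, the exact Lipschitz
constant in~$\cS^p$ of the absolute value of self-adjoint operators.

\section{Spectral shift in the plane}

\subsection*{Determinants and subdiagonal algebras}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial
state~$\tau$.  We write $\|X\|_p=\tau(|X|^p)^{1/p}$, and
$\Det X=\exp\tau(\log|X|)$ for the Fuglede--Kadison determinant, which
is multiplicative~\cite{FK}.  For $Z\in\cM$ and $w\in\Cx$ we set
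$$ Z_\theta:=\Re(e^{-i\theta}Z),\qquad w_\theta:=\Re(e^{-i\theta}w). $$
The area measure on $\Cx$ is denoted by $dw$.  Complex powers and
logarithms are the principal ones.

We need two results of Brown~\cite{Br}.  First, for $X,Y\in\cM$ the
function $\zeta\mapsto\log\Det(X+\zeta Y)$ is subharmonic or
identically~$-\infty$, so that
\begin{equation}\label{submean}
  \frac1{2\pi}\int_0^{2\pi}\log\Det(X+e^{i\theta}Y)\,d\theta
  \ge\log\Det X.
\end{equation}
To state the second, let us call a compactly supported probability
measure $\nu$ on~$\Cx$ \emph{subordinate} to $Z\in\cM$ if
$\int\lambda\,d\nu(\lambda)=\tau(Z)$ and
\begin{equation}\label{subordinate}
  \int\log|\lambda-w|\,d\nu(\lambda)\le\log\Det(Z-w),\qquad w\in\Cx.
\end{equation}
Every $Z$ has a subordinate measure, namely its Brown measure, for
which~\eqref{subordinate} is an equality.

Let $\cA\subseteq\cM$ be a weak$^*$ closed unital subalgebra, and let
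$\cE$ be the trace preserving conditional expectation onto
$\cD=\cA\cap\cA^*$.  The algebra $\cA$ is (finite) \emph{subdiagonal}
if $\cE$ is multiplicative on $\cA$ and $\cA+\cA^*$ is weak$^*$ dense
in~$\cM$.  Then $\cA_0=\cA\cap\ker\cE$ is an ideal of~$\cA$ on which
$\tau$ vanishes.  The sum $\cA+\cA^*=\cA_0+\cD+\cA_0^*$ is orthogonal
in $L^2$ and dense in $L^p$, $p<\infty$.  On this sum we define
$$ \cP(a+d+b^*)=a+d,\qquad \cH(a+d+b^*)=-ia+ib^*,\qquad
   a,b\in\cA_0,\ d\in\cD. $$
Such an algebra is automatically maximal~\cite{Ex}, and
Labuschagne~\cite{La} proved that it satisfies Jensen's inequality
\begin{equation}\label{jensen}
  \Det\cE(Z)\le\Det Z,\qquad Z\in\cA.
\end{equation}
(For block triangular matrices, which suffice for
Theorem~\ref{Schatten}, this is an obvious equality.)  In particular,
if $Z\in\cA$ and $\cE(Z)$ is self-adjoint, then the spectral
distribution of $\cE(Z)$ is subordinate to~$Z$.

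\subsection*{Koplienko's functions and their common source}

Let $\nu$ be subordinate to~$Z$.  Let $\sigma_\theta$ be the spectral
distribution of $Z_\theta$ minus the image of $\nu$ under
$w\mapsto w_\theta$.  These signed measures are supported in a fixed
interval $[-M,M]$, have variation at most~$2$ and annihilate affine
functions.  Hence
$$ \kappa_\theta(x):=\int(y-x)_+\,d\sigma_\theta(y) $$
is continuous, supported in $[-M,M]$ and bounded uniformly
in~$\theta$.  By Taylor's formula,
\begin{equation}\label{koplienko}
  \tau(f(Z_\theta))-\int f(\lambda_\theta)\,d\nu(\lambda)
  =\int_\Rl f''(x)\,\kappa_\theta(x)\,dx
\end{equation}
whenever $f'$ is locally absolutely continuous.

Suppose for a moment that $Z\in\cA$ and that $\nu$ is the distribution
of the self-adjoint operator $N=\cE(Z)$.  Then
$\tau(f'(N_\theta)(Z_\theta-N_\theta))=0$, so the left hand side
of~\eqref{koplienko} is the second order Taylor remainder of
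$\tau(f(\cdot))$ at~$N_\theta$.  Thus $\kappa_\theta$ is Koplienko's
spectral shift function~\cite{Ko} of the pair $(N_\theta,Z_\theta)$.

\begin{theorem}\label{Planar}
  Let $\nu$ be subordinate to $Z\in\cM$.  There is a non-negative
  function $\eta\in L^1(\Cx)$ whose projection under
  $w\mapsto w_\theta$ is $\kappa_\theta$ for every~$\theta$.
  Consequently,
  \begin{equation}\label{trace}
    \tau(f(Z_\theta))=\int f(\lambda_\theta)\,d\nu(\lambda)
    +\int_\Cx f''(w_\theta)\,\eta(w)\,dw
  \end{equation}
  for every $\theta$ and every $f$ with locally absolutely continuous
  derivative.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Planar}]
  We write down Radon's inversion formula and check its sign.  Let
  $$ u_\theta(x)=\int\log|x-y|\,d\sigma_\theta(y),\qquad
     \eta(w)=\frac1{4\pi^2}\int_0^{2\pi}u_\theta(w_\theta)\,d\theta. $$
  Since $\sigma_\theta$ annihilates affine functions,
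  $u_\theta(x)=O(x^{-2})$ at infinity, and the functions $u_\theta$
  are uniformly bounded in $L^1(\Rl)$.  So $\eta$ is defined almost
  everywhere and $\int_{|w|<r}|\eta|\,dw=O(r)$.

  With $Y=Z-w$ we have
  $$ u_\theta(w_\theta)=\log\Det\bigl(Y+e^{2i\theta}Y^*\bigr)
     -\int\log\bigl|(\lambda-w)+e^{2i\theta}\,
     \overline{(\lambda-w)}\bigr|\,d\nu(\lambda). $$
  By~\eqref{submean}, the mean over $\theta$ of the first term is at
  least $\log\Det(Z-w)$.  The mean of the integral equals
  $\int\log|\lambda-w|\,d\nu(\lambda)$, which is finite for almost
  every~$w$.  Therefore $\eta\ge0$ by~\eqref{subordinate}.

  Normalize the Fourier transform on $\Rl$ and on $\Cx=\Rl^2$ by
  $\hat u(\xi)=\int u(x)e^{-i\langle x,\xi\rangle}dx$.  From
  $u_\theta'=\mathrm{p.v.}\frac1x*\sigma_\theta$ and
  $\sigma_\theta=\kappa_\theta''$ we get
  $$ \hat u_\theta(k)=-\pi\,\hat\sigma_\theta(k)/|k|
     =\pi|k|\,\hat\kappa_\theta(k). $$
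  Since $\sigma_{\theta+\pi}$ is the reflection of $\sigma_\theta$,
  the formula
  $$ K(ke^{i\theta})=\hat\kappa_\theta(k)=-\hat\sigma_\theta(k)/k^2,
     \qquad k\in\Rl\setminus\{0\}, $$
  defines a bounded continuous function on $\Cx\setminus\{0\}$.  For a
  Schwartz function $\varphi$ on~$\Cx$, Fourier inversion in the
  direction $ie^{i\theta}$ gives
  $$ \int_\Cx u_\theta(w_\theta)\,\hat\varphi(w)\,dw
     =2\pi\int_\Rl\hat u_\theta(k)\,\varphi(ke^{i\theta})\,dk. $$
  It follows that
  $$ \int_\Cx\eta\,\hat\varphi\,dw
     =\frac12\int_0^{2\pi}\!\!\int_\Rl\hat\kappa_\theta(k)\,
       \varphi(ke^{i\theta})\,|k|\,dk\,d\theta
     =\int_\Cx K\varphi\,dw. $$
  Choose $\hat\varphi(w)=e^{-\epsilon|w|^2}$, so that $\varphi$ is a
  probability density.  Monotone convergence shows that
  $\int\eta\le\|K\|_\infty$.  Thus $\hat\eta$ is continuous, and
  $\hat\eta(ke^{i\theta})=\hat\kappa_\theta(k)$ for all $k$
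  and~$\theta$.  This says that the projection of $\eta$
  is~$\kappa_\theta$, and~\eqref{trace} follows
  from~\eqref{koplienko}.
\end{proof}

\subsection*{A commutative model for homogeneous functions}

A function $\Phi:\Cx\to\Rl$ is called $p$-homogeneous if
$\Phi(tw)=t^p\Phi(w)$ for $t\ge0$.  For matrices, the existence of a
positive measure satisfying~\eqref{model} below is due to
Hein\"avaara~\cite{He}.  It is the inequality~\eqref{domination} that
connects this measure with triangularity.

\begin{theorem}\label{Model}
  Let $Z\in\cM$ and let $p>1$ be non-integral.  There is a finite
  positive measure $m$ on the unit circle $\T$ such that
  \begin{equation}\label{model}
    \tau\bigl((Z_\theta)_+^p\bigr)=\int_\T(\zeta_\theta)_+^p\,dm(\zeta),
    \qquad\theta\in\Rl.
  \end{equation}
  Moreover, if $\nu$ is subordinate to $Z$ and $\Phi$ is continuous,
  subharmonic and $p$-homogeneous, then
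  \begin{equation}\label{domination}
    \int\Phi\,d\nu\le\int_\T\Phi\,dm.
  \end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Model}]
  We identify a $p$-homogeneous function with its restriction
  to~$\T$.  Fix a subordinate measure $\nu$ and let $\eta$ be given by
  Theorem~\ref{Planar}.  Averaging~\eqref{trace} for $f(x)=|x|^p$
  over~$\theta$, we see that $\int|w|^{p-2}\eta\,dw<\infty$.  Hence
  \begin{equation}\label{Lambda}
    \Lambda_Z(\Phi):=\int\Phi\,d\nu+\int_\Cx\Delta\Phi\cdot\eta\,dw,
    \qquad\Phi\in C^\infty(\T),
  \end{equation}
  is continuous for the norm of $C^2(\T)$.

  For $h\in C^\infty(\T)$ let
  $\Phi_h(w)=\int_0^{2\pi}(w_\theta)_+^p\,h(\theta)\,d\theta$.
  Integrating~\eqref{trace} for $f(x)=x_+^p$ against~$h$ gives
  \begin{equation}\label{ridge}
    \Lambda_Z(\Phi_h)=\int_0^{2\pi}\tau\bigl((Z_\theta)_+^p\bigr)\,
    h(\theta)\,d\theta.
  \end{equation}
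  On the circle, $\Phi_h$ is the convolution of $h$ with $\cos_+^p$,
  and
  $$ \int_{-\pi/2}^{\pi/2}\cos^p\theta\;e^{ik\theta}\,d\theta
     =\frac{2^{-p}\,\pi\,\Gamma(p+1)}
     {\Gamma\bigl(1+\frac{p+k}2\bigr)\Gamma\bigl(1+\frac{p-k}2\bigr)}
     \ne0,\qquad k\in\mathbb Z, $$
  because $p$ is not an integer.  So the functions $\Phi_h$ include
  all trigonometric polynomials and are dense in $C^2(\T)$.
  By~\eqref{ridge}, the functional $\Lambda_Z$ does not depend
  on~$\nu$.

  Next, let $Lw=\alpha w+\beta\bar w$ be an invertible real linear map
  and put $LZ=\alpha Z+\beta Z^*$.  We claim that
  \begin{equation}\label{covariance}
    \Lambda_Z(\Phi\circ L)=\Lambda_{LZ}(\Phi).
  \end{equation}
  Write $\alpha e^{-i\theta}+\bar\beta e^{i\theta}
  =\ell(\theta)e^{-i\omega(\theta)}$, where $\ell>0$ is smooth and
  $\omega$ is a diffeomorphism of the circle.  Then
  $(Lw)_\theta=\ell(\theta)w_{\omega(\theta)}$ and
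  $(LZ)_\theta=\ell(\theta)Z_{\omega(\theta)}$.  By~\eqref{ridge} and
  a change of variable, for $\Phi=\Phi_h$ both sides
  of~\eqref{covariance} equal
  $\int\ell(\theta)^p\,\tau((Z_{\omega(\theta)})_+^p)\,h(\theta)\,
  d\theta$.  The claim follows by density.

  We now prove that $\Lambda_Z$ is positive.  The function equal to
  $\Re(w^p)$ for $|\arg w|<\pi/(2p)$, and to zero elsewhere, is
  non-negative, subharmonic and $p$-homogeneous.  Averaging it over
  small rotations, we get a function $\Psi$ with the same properties
  which is smooth on~$\T$.  Since $\pi/(2p)<\pi/2$, we may arrange
  that $\Psi(x+iy)=0$ for $x\le0$ and
  $$ \Psi(x+iy)=x^p\,\psi(y/x)\ \ \text{for}\ x>0,\qquad
     0\le\psi\in C_c^\infty(\Rl),\quad\int\psi=1. $$
  By~\eqref{Lambda}, applied to $LZ$ and its Brown measure, we have
  $\Lambda_{LZ}(\Psi)\ge0$.  Thus $\Lambda_Z(\Psi\circ L)\ge0$ for
  every~$L$.  In particular, $\Lambda_Z$ is non-negative on all
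  rotations of
  $$ \Psi_\epsilon(x+iy)=\epsilon^{-1}\Psi(x+iy/\epsilon). $$
  For $|\theta|<\pi/2$ we have $\Psi_\epsilon(e^{i\theta})
  =\epsilon^{-1}\psi(\epsilon^{-1}\tan\theta)\cos^p\theta$, so these
  functions form an approximate identity on $\T$ as $\epsilon\to0$.
  Therefore, for $0\le\Phi\in C^\infty(\T)$,
  $$ \Lambda_Z(\Phi)=\lim_{\epsilon\to0}\Lambda_Z(\Phi*\Psi_\epsilon)
     =\lim_{\epsilon\to0}\int_0^{2\pi}\Phi(e^{i\theta})\,
     \Lambda_Z\bigl(\Psi_\epsilon(e^{-i\theta}\,\cdot)\bigr)\,d\theta
     \ge0. $$

  So $\Lambda_Z$ is given by a finite positive measure~$m$.  Both
  sides of~\eqref{model} are continuous in~$\theta$, and they agree
  by~\eqref{ridge}.  If $\Phi$ is smooth on~$\T$,
  then~\eqref{domination} is immediate from~\eqref{Lambda}.  In
  general we approximate $\Phi$, uniformly on~$\T$, by smooth averages
  of its rotations.
\end{proof}

Adding~\eqref{model} for $\theta$ and $\theta+\pi$, we obtain
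\begin{equation}\label{norms}
  \|Z_\theta\|_p^p=\int_\T|\zeta_\theta|^p\,dm(\zeta),\qquad
  \int_0^{2\pi}\|Z_\theta\|_p^p\,d\theta
  =m(\T)\int_0^{2\pi}|\cos\theta|^p\,d\theta.
\end{equation}

\subsection*{The total mass of the model}

The measure $m$ does not reproduce the norm of $Z$ itself.  For $p<2$,
however, it gives an upper bound.

\begin{lemma}\label{Mass}
  If $1<p<2$, then $\|Z\|_p^p\le m(\T)$.
\end{lemma}

We use Horn's inequality in the form of~\cite[Theorem~4.2]{FaKo}.  If
$\mu_s$ denotes the generalized singular numbers, $f$ is continuous
and increasing, $f(0)=0$ and $t\mapsto f(e^t)$ is convex, then
\begin{equation}\label{horn}
  \int_0^1f(\mu_s(XY))\,ds\le\int_0^1f(\mu_s(X)\mu_s(Y))\,ds.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{Mass}]
  Let $Y\in\cM$ and $k=\|Y\|_\infty^2$.  We first solve the equation
  $$ G=1+YG^{-1}Y^*,\qquad G\ge1. $$
  Put $G_0=1$ and $G_{n+1}=1+YG_n^{-1}Y^*$, so that $1\le G_n\le1+k$.
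  For $0\le Q\le k$ and $t\ge1$ we have
  $1+tQ\le\bigl(1+\frac k{1+k}(t-1)\bigr)(1+Q)$.  By induction,
  $t_n^{-1}G_n\le G_{n+1}\le t_nG_n$ with $t_n=1+k(\frac k{1+k})^n$.
  So $G_n$ converges in norm to a solution~$G$.

  The equation for $G$ yields the factorization
  $$ 1+2iY_\theta=\bigl(1+ie^{-i\theta}YG^{-1}\bigr)\,G\,
     \bigl(1+ie^{i\theta}G^{-1}Y^*\bigr), $$
  and~\eqref{submean} gives
  $$ \frac1{2\pi}\int_0^{2\pi}\log\Det(1+2iY_\theta)\,d\theta
     \ge\tau(\log G). $$
  For a scalar $y\ge0$ the solution is
  $g(y)=\frac12+(\frac14+y^2)^{1/2}>y$, and the same factorization
  shows that
  $\frac1{2\pi}\int_0^{2\pi}\log|1+2iy\cos\theta|\,d\theta=\log g(y)$.

  By the polar decomposition of $YG^{-1/2}$, we can write
  $Y=(G-1)^{1/2}UG^{1/2}$ with $\|U\|_\infty\le1$.  The function
  $f=\log g$ is admissible in~\eqref{horn}, because sums of log-convex
  functions are log-convex.  Since $g(\sqrt{t(t-1)})=t$ for $t\ge1$,
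  we get $\tau(\log g(|Y|))\le\tau(\log G)$.  Altogether,
  $$ \int_0^{2\pi}\tau\bigl(\log\bigl|1+2i|Y|\cos\theta\bigr|\bigr)
     \,d\theta\le
     \int_0^{2\pi}\tau\bigl(\log|1+2iY_\theta|\bigr)\,d\theta. $$
  Take $Y=tZ/2$ and integrate against $t^{-1-p}dt$.  For real $x$ and
  $p<2$,
  $$ \int_0^\infty\log|1+itx|\;t^{-1-p}\,dt=\const|x|^p $$
  with a finite positive constant.  Hence
  $\|Z\|_p^p\int|\cos\theta|^p\,d\theta\le
  \int\|Z_\theta\|_p^p\,d\theta$, and~\eqref{norms} finishes the
  proof.
\end{proof}

\subsection*{A weighted distance estimate}

The preceding results will give the norm of $\cP$ for $p>4$.  For
$2<p<4$ we need a different estimate.  It also comes from a second
order Taylor remainder, this time that of the logarithm of the
determinant.

\begin{theorem}\label{Weighted}
  Let $\cA$ be subdiagonal, let $C\in\cA_0$ and let $R\in\cM$ be
  positive and invertible.  If $1<q<2$, then
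  $$ \bigl\|(R-C)\,R^{\frac q2-1}\bigr\|_2^2
     \ge\sin^2\frac\pi{2q}\;\tau(R^q). $$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Weighted}]
  Put $c=\cos\frac\pi{2q}$, $s=\sin\frac\pi{2q}$ and $z=c(c+is)$.
  Then
  $$ \Re z=|z|^2=c^2,\qquad\Re(z^q)=0,\qquad z^{q-1}=c^{q-1}(s+ic). $$
  For $\lambda>0$ let
  $D_\lambda=|\lambda+zR|^2=\lambda^2+2c^2\lambda R+c^2R^2$.  Since
  $\log t\le t-1$, every $S\in\cM$ satisfies
  $2\log\Det S\le\tau(S^*S)-1$.  We take
  $S=(\lambda+C)D_\lambda^{-1/2}$.  By~\eqref{jensen} we have
  $\Det(\lambda+C)\ge\lambda$, and so
  $$ -\tau\bigl(\log(D_\lambda/\lambda^2)\bigr)\le
     \tau\Bigl(D_\lambda^{-1}\bigl(C^*C-c^2R^2
     +2\lambda(\Re C-c^2R)\bigr)\Bigr). $$
  As $\tau(C)=0$, this can be rewritten as
  \begin{multline}\label{pointwise}
    2\,\Re\tau\Bigl(\frac{zR}\lambda
      -\log\Bigl(1+\frac{zR}\lambda\Bigr)\Bigr)
    \le\tau\bigl(D_\lambda^{-1}(C^*C-c^2R^2)\bigr)\\
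    -2\,\tau\bigl((\lambda^{-1}-\lambda D_\lambda^{-1})
      (\Re C-c^2R)\bigr).
  \end{multline}

  We integrate~\eqref{pointwise} against $\lambda^{q-1}d\lambda$ over
  $(0,\infty)$.  All the integrals converge in norm, because $1<q<2$
  and $R$ is invertible.  By scaling and analytic continuation, there
  are $k_1,k_2>0$ such that, for $w\notin(-\infty,0]$,
  \begin{equation}\label{mellin}
    \int_0^\infty\Bigl(\frac w\lambda
      -\log\Bigl(1+\frac w\lambda\Bigr)\Bigr)\lambda^{q-1}d\lambda
      =k_1w^q,\qquad
    \int_0^\infty\frac{w\,\lambda^{q-2}}{\lambda+w}\,d\lambda
      =k_2w^{q-1}.
  \end{equation}
  Thus the left hand side of~\eqref{pointwise} integrates to
  $2k_1\Re(z^q)\,\tau(R^q)=0$.  Again by scaling,
  $$ \int_0^\infty D_\lambda^{-1}\lambda^{q-1}d\lambda=aR^{q-2},\qquad
     \int_0^\infty(\lambda^{-1}-\lambda D_\lambda^{-1})\,
     \lambda^{q-1}d\lambda=c^2(2a+b)R^{q-1}, $$
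  where
  $$ a=\int_0^\infty\frac{\lambda^{q-1}\,d\lambda}{|\lambda+z|^2},
     \qquad
     b=\int_0^\infty\frac{\lambda^{q-2}\,d\lambda}{|\lambda+z|^2}. $$
  For $w=z$, the second formula in~\eqref{mellin} reads
  $az+c^2b=k_2c^{q-1}(s+ic)$.  Its imaginary part gives
  $k_2c^{q-1}=sa$, and then its real part gives $c^2(a+b)=s^2a$.
  Hence $c^2(2a+b)=a$.  Dividing by $a$, we arrive at
  $$ 0\le\tau(R^{q-2}C^*C)-2\,\tau(R^{q-1}\Re C)+c^2\tau(R^q)
     =\tau\bigl(R^{q-2}|R-C|^2\bigr)-s^2\tau(R^q), $$
  as required.
\end{proof}

\section{Proof of the main result}

\begin{theorem}\label{Main}
  Let $\cA\subseteq\cM$ be a finite subdiagonal algebra and let
  $1<p<\infty$.  Then
  $$ \|\cH X\|_p\le h_p\,\|X\|_p\qquad\text{and}\qquad
     \|\cP X\|_p\le\frac1{\sin(\pi/p)}\,\|X\|_p $$
  for every $X\in\cA+\cA^*$, and hence for every $X\in L^p(\cM,\tau)$.
\end{theorem}

We begin with some reductions.  On $L^2$ the operator $\cP$ is an
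orthogonal projection and $\cH$ is a skew-adjoint contraction.  This
settles $p=2$.  By duality, it remains to treat $\cH$ for $1<p<2$ and
$\cP$ for $p>2$.  The value $p=4$ may be omitted, because the norm of
a fixed element of $\cM$ is continuous in~$p$.  Finally, $M_2(\cA)$ is
subdiagonal in $M_2(\cM)$, its Hilbert transform acts entrywise, and
$\cH(X^*)=(\cH X)^*$.  Passing from $X$ to
$$ \begin{pmatrix}0&X\\X^*&0\end{pmatrix}, $$
we may therefore assume that $X$ is self-adjoint in the estimate
for~$\cH$.

\subsection*{The Hilbert transform}

The first estimate of the next theorem is what remains to be shown
for~$\cH$.  The second will be used for~$\cP$.

\begin{theorem}\label{Completion}
  Let $1<p<2$ and $\alpha=\frac\pi{2p}$.  If $A\in\cA+\cA^*$ is
  self-adjoint, then
  $$ \|\cH A\|_p\le\tan\alpha\;\|A\|_p\qquad\text{and}\qquad
     \|A+i\cH A\|_p\le\frac1{\cos\alpha}\,\|A\|_p. $$
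\end{theorem}

The scalar ingredient is an inequality of Ess\'en~\cite{Es} and
Verbitsky~\cite{Ve}, whose short proof we include.

\begin{lemma}\label{Scalar}
  Let $p$ and $\alpha$ be as above.  The function
  $\Phi(x+iy)=\Re\bigl((|x|+iy)^p\bigr)$ is subharmonic, and
  $$ 1\le\frac{|\Re\zeta|^p}{\cos^p\alpha}-\tan\alpha\;\Phi(\zeta),
     \qquad\zeta\in\T. $$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Scalar}]
  The function $\Phi$ is even in $x$ and harmonic for $x>0$, and
  $\partial_x\Phi(0^++iy)=p\,\Re\bigl((iy)^{p-1}\bigr)\ge0$.  So it is
  subharmonic.  By symmetry, we have to show that
  $$ v(\theta)=\frac{\cos^p\theta}{\cos^p\alpha}
     -\tan\alpha\,\cos p\theta\ge1,\qquad 0<\theta<\frac\pi2. $$
  With $t=\tan\theta$ we have
  $$ \frac{v'(\theta)}{p\sin\theta\cos^{p-1}\theta}
     =\tan\alpha\;\frac{\Im\bigl((1+it)^p\bigr)}t
     -\frac1{\cos^p\alpha}. $$
  The function $\Im\bigl((1+it)^p\bigr)$ vanishes at $0$, and its
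  second derivative $-p(p-1)\Im\bigl((1+it)^{p-2}\bigr)$ is positive
  for $t>0$.  Hence the right hand side increases with~$t$.  It
  vanishes at $\theta=\alpha$, so $v\ge v(\alpha)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Completion}]
  Write $A=a+d+a^*$ with $a\in\cA_0$ and $d=d^*\in\cD$.  Then
  $Z=A+i\cH A=d+2a$ belongs to~$\cA$, and the distribution $\nu$ of
  $d$ is subordinate to~$Z$.  Let $m$ be the measure of
  Theorem~\ref{Model}.  Since $\Phi\ge0$ on~$\Rl$, the
  inequality~\eqref{domination} gives $\int\Phi\,dm\ge0$.  Integrating
  Lemma~\ref{Scalar} and using~\eqref{norms}, we find
  $$ m(\T)\le\frac{\|A\|_p^p}{\cos^p\alpha}. $$
  Together with Lemma~\ref{Mass}, this proves the second estimate.
  Since $p/2<1$, the reverse Minkowski inequality in $L^{p/2}(m)$
  and~\eqref{norms} give
  $$ \|A\|_p^2+\|\cH A\|_p^2
     =\|(\Re\zeta)^2\|_{L^{p/2}(m)}+\|(\Im\zeta)^2\|_{L^{p/2}(m)}
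     \le m(\T)^{2/p}\le\frac{\|A\|_p^2}{\cos^2\alpha}, $$
  which is the first estimate.
\end{proof}

\subsection*{The Riesz projection}

Let $X\in\cA+\cA^*$ and $W=\cP X$.  Then $W\in\cA$ and
$(W-X)^*\in\cA_0$.

Assume first that $p>4$.  Let $r=p/(p-2)\in(1,2)$ be the exponent
conjugate to $p/2$, and note that $\cos\frac\pi{2r}=\sin\frac\pi p$.
Take a self-adjoint $A\in\cA+\cA^*$ with $\|A\|_r\le1$ and put
$Z=A+i\cH A\in\cA$.  The product $ZW(W-X)^*$ lies in $\cA_0$ and so
has zero trace.  By H\"older's inequality and
Theorem~\ref{Completion},
$$ \tau(AWW^*)=\Re\tau(ZWW^*)=\Re\tau(ZWX^*)
   \le\frac{\|W\|_p\,\|X\|_p}{\sin(\pi/p)}. $$
The supremum of the left hand side over all such $A$ is
$\|WW^*\|_{p/2}=\|W\|_p^2$.  The estimate for $\cP$ follows.

Assume now that $2<p<4$.  We apply Theorem~\ref{Weighted} with
$$ q=p/2,\qquad R=W^*W+\epsilon,\qquad C=(W-X)^*W\in\cA_0, $$
where $\epsilon>0$.  Here $R-C=X^*W+\epsilon$ and
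$\|WR^{-1/2}\|_\infty\le1$.  Since $\frac12=\frac1p+\frac{q-1}{2q}$,
H\"older's inequality gives
$$ \sin\frac\pi p\;\|R\|_q^{\frac q2}
   \le\bigl\|X^*WR^{\frac q2-1}\bigr\|_2+\epsilon^{\frac q2}
   \le\|X\|_p\,\|R\|_q^{\frac{q-1}2}+\epsilon^{\frac q2}. $$
As $\epsilon\to0$ we have $\|R\|_q\to\|W\|_p^2$, and we obtain
$\sin\frac\pi p\,\|W\|_p\le\|X\|_p$.  This ends the proof of
Theorem~\ref{Main}.

\subsection*{Schatten classes and Volterra operators}

From now on, the norms of matrices and of compact operators are taken
with respect to the standard trace.

\begin{proof}[Proof of Theorem~\ref{Schatten}]
  Upper triangular $n\times n$ matrices form a subdiagonal algebra,
  and finite matrices are dense in~$\cS^p$.  So the upper bounds
  in~(2) follow from Theorem~\ref{Main}.  More generally, let
  $E_1,\dots,E_n$ be orthogonal projections with sum~$1$ on a Hilbert
  space, and let $\cH_EX=-i\sum_{j,k}\sgn(k-j)E_jXE_k$.  Then
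  \begin{equation}\label{block}
    \|\cH_EX\|_p\le h_p\|X\|_p,\qquad X\in\cS^p.
  \end{equation}
  In finite dimensions this is Theorem~\ref{Main} for block triangular
  matrices.  The general case follows on compressing $X$ by finite
  rank projections which commute with the~$E_j$.

  Let $V$ be a Volterra operator with $\Im V\in\cS^p$ and let
  $\epsilon>0$.  By the triangular representation theorem
  (\cite[Chapter~I]{GK}, \cite{Ri}), there are $E_1,\dots,E_n$ as
  above such that $E_jVE_k=0$ for $j>k$ and the operator
  $D=\sum_jE_jVE_j$ has norm less than~$\epsilon$.  Then
  $\cH_E(\Im V)=-\Re(V-D)$, so $\|\Re(V-D)\|_p\le h_p\|\Im V\|_p$.
  The norm of $\cS^p$ is lower semicontinuous under weak operator
  convergence, and letting $\epsilon\to0$ proves the inequality
  in~(1).

  For the lower bounds we recall the classical examples
  (cf.~\cite{GK, GKr, NR}).  For a trigonometric polynomial $\varphi$,
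  the Toeplitz matrix $T_N(\varphi)=(\hat\varphi(k-j))_{j,k=1}^N$
  differs in a bounded number of entries from the circulant matrix
  with eigenvalues $\varphi(e^{2\pi il/N})$.  Hence
  $N^{-1/p}\|T_N(\varphi)\|_p\to\|\varphi\|_{L^p(\T)}$.  For
  $0<\gamma<1/p$, the function
  $g_\gamma(\zeta)=\bigl(\frac{1+\zeta}{1-\zeta}\bigr)^\gamma$ belongs
  to~$H^p$ and has argument $\pm\pi\gamma/2$ on~$\T$.  Also
  $\|g_\gamma\|_p\to\infty$ as $\gamma\uparrow1/p$.  Approximate
  $(g_\gamma-1)/\|g_\gamma\|_p$ by analytic polynomials vanishing
  at~$0$ and pass to the normalized Toeplitz matrices.  This produces
  strictly upper triangular matrices $V_n$ such that
  $$ \|aV_n+bV_n^*\|_p\to|ae^{i\pi/p}+b|,\qquad a,b\in\Rl. $$
  In particular, $\|\Re V_n\|_p\to\cos\frac\pi{2p}$ and
  $\|\Im V_n\|_p\to\sin\frac\pi{2p}$.  The operators $V_n$ and $iV_n$
  show that $h_p$ cannot be lowered in~(1).  Since
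  $\cH(\Re V_n)=\Im V_n$ and $\cH(\Im V_n)=-\Re V_n$, we also get
  $\|\cH\|\ge h_p$.  Finally, $X_n=V_n-\cos\frac\pi p\;V_n^*$
  satisfies $\|X_n\|_p\to\sin\frac\pi p$ and
  $\|\cP X_n\|_p=\|V_n\|_p\to1$.
\end{proof}

\section{Concluding remarks}

Davies~\cite{Da} proved that the absolute value is a Lipschitz map
on~$\cS^p$, $1<p<\infty$.  The best constant is known to be of order
$p^2/(p-1)$; see~\cite{CMPS}.  Combining~\eqref{block} with the
integral representation of divided differences used in~\cite{PS}, we
can find its value for self-adjoint operators.

\begin{corollary}\label{Abs}
  Let $1<p<\infty$.  If $A$ and $B$ are bounded self-adjoint operators
  with $A-B\in\cS^p$, then
  $$ \bigl\||A|-|B|\bigr\|_p\le h_p\,\|A-B\|_p. $$
  The constant $h_p$ is the best possible.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{Abs}]
  The absolute value is strongly continuous on bounded sets of
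  self-adjoint operators.  By compression and lower semicontinuity, we
  may thus assume that $A=\sum_xxE_x$ and $B=\sum_yyF_y$ are matrices,
  written in their spectral decompositions.  Since
  $|x|-|y|=(x-y)\int_0^1\sgn(tx+(1-t)y)\,dt$, we have
  $$ |A|-|B|=\int_0^1\sum_{x,y}\sgn\bigl(tx+(1-t)y\bigr)\,
     E_x(A-B)F_y\,dt. $$
  Up to the factor $i$, the integrand is the upper right corner of
  $\cH_G\bigl(\begin{smallmatrix}0&A-B\\0&0\end{smallmatrix}\bigr)$,
  where $G$ is the family of spectral projections of
  $tA\oplus(t-1)B$, listed by increasing eigenvalue.  So the
  inequality follows from~\eqref{block}.

  Conversely, let $X$ be an $n\times n$ matrix and
  $D=\mathrm{diag}(M,M^2,\dots,M^n)$, $M>1$.  Differentiate the
  absolute value at $D\oplus(-D)$ in the direction
  $\bigl(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\bigr)$.  The
  derivative is the matrix of the same form in which $x_{jk}$ is
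  multiplied by the divided difference $(M^j-M^k)/(M^j+M^k)$.  This
  tends to $\sgn(j-k)$ as $M\to\infty$.  Hence the Lipschitz constant
  is at least $\|\cH\|_{\cS^p\to\cS^p}=h_p$.
\end{proof}

Theorem~\ref{Main} applies to the algebra of $n\times n$ matrices over
$H^\infty(\T)$.  Consequently, the Riesz projection and the
conjugation operator have the same norms on $L^p(\T;\cS^p)$ as
on~$L^p(\T)$.

We also note that the identity~\eqref{model} involves no
triangularity.  It extends to integers $p\ge2$ by taking weak$^*$
limits of the measures~$m$, whose masses stay bounded
by~\eqref{norms}.  With $Z=A+iB$, it shows that the real span of two
self-adjoint elements $A,B$ of any tracial von Neumann algebra embeds
isometrically into a commutative $L^p$-space, $1<p<\infty$.  If
$A,B\ge0$, then~\eqref{model} forces $m$ to be carried by the first
quadrant.  For integral $p$, the polynomial $t\mapsto\tau((A+tB)^p)$
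therefore has non-negative coefficients.  For matrices, this is the
Lieb--Seiringer form~\cite{LS} of the Bessis--Moussa--Villani
conjecture, proved by Stahl~\cite{St} and again in~\cite{He}.  The
relation of that conjecture to the sign of spectral shift functions is
studied in~\cite{PrSk}.

\end{document}
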